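\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}\newcommand{\Sp}{\mathbb S^2}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathsf D}\newcommand{\rr}{\mathfrak r}
\newcommand{\ep}{\varepsilon}\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Synchronisation and chaos for the stochastic\\ Landau--Lifschitz--Gilbert equation in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the pathwise long time behaviour of the stochastic Landau--Lifschitz--Gilbert equation on an interval, with a noise that depends on the space variable. Let $\nu$ be the damping and $\sqrt{\nu\theta}$ the amplitude of the noise. For fixed $\nu$ and small $\theta$, any two solutions driven by the same noise converge to each other exponentially fast, and the top Lyapunov exponent is negative. For $\nu\to0$ and $\nu^{1-\kappa}\le\theta\le\nu^\kappa$, with noise on all Fourier modes, the exponent is positive and asymptotic to $\Gamma\nu^{1/3}\theta^{2/3}$, with an explicit $\Gamma$. Thus a weakly damped wire passes from synchronisation to chaos as the noise grows. The lower bound uses the component of the noise parallel to the magnetisation, which leaves the solution unchanged but rotates its perturbations.
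\end{abstract}

\section{Introduction}
The magnetisation of a thin ferromagnetic wire is described by a map $u$ from $D=(0,\pi)$ to the unit sphere $\Sp$. When only the exchange energy is retained and thermal fluctuations are included, it solves the stochastic Landau--Lifschitz--Gilbert (LLG) equation
\begin{equation}\label{LLG}
du=\big[u\times u_{xx}-\nu\,u\times(u\times u_{xx})\big]dt+\sqrt{\nu\theta}\;u\times\circ\,dW,\qquad u_x=0\ \text{ on }\partial D .
\end{equation}
Here $\nu\in(0,1]$ is the damping. The parameter $\theta\in(0,1]$ acts as a temperature, since the stationary energy is of order $\theta$; this is the scaling of \cite{GHo}. We extend all functions evenly to $\T=\mathbb R/2\pi\mathbb Z$.

\begin{assumption}\label{A1}
$W_t=\sum_jg_jB^j_t$, where the $B^j$ are independent Brownian motions in $\mathbb R^3$ and the $g_j$ are even real functions, not all constant, with $\sum_j\|g_j\|^2_{C^{s-1}(\T)}<\infty$ for an integer $s\ge7$.
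\end{assumption}
\begin{assumption}\label{A2}
$g_j=h_j\cos(jx)$ for $j\ge0$, with $c(1+j)^{-s}\le h_j\le C(1+j)^{-s}$ for an integer $s\geq 7$.
\end{assumption}
The second assumption implies the first. The first allows a single profile, $W=h(x)B$.

Well-posedness of \eqref{LLG} is due to Brze\'zniak, Goldys and Jegaraj \cite{BGJ} and to Gussetti and Hocquet \cite{GH}. Gussetti \cite{G} constructed ergodic invariant measures and described the individual trajectories for large times when the noise is constant in space. Such a noise is a rigid rotation: two constant initial data keep their distance forever. The long time behaviour for space dependent noise was left open in \cite{G}. The question is whether one realisation of the noise selects one trajectory (synchronisation by noise, see \cite{FGS}), or whether small perturbations are amplified.

The relevant quantity is the top Lyapunov exponent. Let $u$ be stationary with law $\mu$, let $J_{r,t}$ be the derivative of $u_r\mapsto u_t$, and set
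\[
\chi=\lim_{t\to\infty}t^{-1}\E\log\|J_{0,t}\|_{L^2\to L^2}\in[-\infty,\infty).
\]
If $\mu$ is ergodic, Kingman's theorem allows us to drop the expectation.

Positive exponents are known for several finite dimensional systems. The mechanism relevant here, noise combined with shear, is analysed in \cite{PW,BG,LY}, and for the Hopf normal form in \cite{CE,Ba}. Weakly damped Galerkin models are treated in \cite{BBP,BP,HS}. For parabolic equations it is already delicate to prove $\chi>-\infty$, because a perturbation may be trapped at high frequencies. This was overcome in \cite{HR,HPRY}, and unique ergodicity of the projective process of the Navier--Stokes equations was proved recently in \cite{LLL,PR}. These works do not show that $\chi$ is positive. We know of no earlier determination of the sign of $\chi$ for \eqref{LLG} with space dependent noise.

\paragraph{The main results.} Both behaviours occur. Let $\mathcal X$ be the set of even maps in $H^{s-1}(\T;\Sp)$.

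\begin{theorem}[Synchronisation]\label{T1}
Let Assumption \ref{A1} hold and fix $\nu\in(0,1]$. There are $c,\theta_0>0$ such that for $\theta\le\theta_0$, and any two solutions $u,u'$ with initial data in $\mathcal X$ and the same noise,
\[
\limsup_{t\to\infty}t^{-1}\log\|u_t-u_t'\|_{L^2}\le-c\,\theta^2\qquad\text{a.s.}
\]
Moreover $\chi\le-c\,\theta^2$ for every invariant measure on $\mathcal X$.
\end{theorem}

\begin{theorem}[Chaos]\label{T2}
Let Assumption \ref{A2} hold and fix $\kappa\in(0,1/2)$. As $\nu\to0$, uniformly in $\theta\in[\nu^{1-\kappa},\nu^\kappa]$ and in the invariant measure on $\mathcal X$,
\[
\chi=(\Gamma+o(1))\,\nu^{1/3}\theta^{2/3},\qquad \Gamma=\gamma_0\,\E\max_{k\ge1}\Big(\frac{k^2h_k^4E_k}{16}\Big)^{1/3}>0 .
\]
Here the $E_k$ are independent standard exponential variables and $\gamma_0\approx0.289$ is the constant of Lemma \ref{nil}.
\end{theorem}
In particular, under Assumption \ref{A2} and for each small fixed $\nu$, the exponent changes sign as $\theta$ increases. Without noise every solution converges to a constant, so both phenomena are created by the noise.

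\paragraph{The proof of synchronisation.} At low temperature $u$ is nearly constant. After a rigid rotation is removed, its mean direction follows at second order an isotropic stochastic flow on $\Sp$ (compare \cite{Ba86}). Along this flow the logarithm of the distance of two points has a negative drift. The drift terms of the expansion are identified by symmetry.

\paragraph{The proof of chaos.} In a parallel frame the linearised equation is a perturbation of the linearised cubic Schr\"odinger equation. In Birkhoff coordinates each mode then behaves like the nilpotent system of Pinsky and Wihstutz \cite{PW}. This produces growth by an arbitrary power of $1/\nu$ on a finite time window, for a well chosen perturbation. The main difficulty is to show that a given perturbation, which may be tiny on the unstable modes, profits from every window.

For this we use that $u\times u=0$. Adding $\int\varphi u\,dt$ to $W$ changes neither the solution nor the later linearised flow, but it rotates tangent vectors. We deduce that consecutive windows can be joined at the cost of a fixed power of $\nu$. The idea that noise destabilises high frequency states comes from \cite{HR,HPRY}; our implementation is different.

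Several questions remain open. We do not treat fixed $\theta$ as $\nu\to0$, the transition region between the two theorems, or anisotropic energies. Theorem \ref{T2} needs noise on all modes.

\paragraph{Organisation of the paper:} Section \ref{s2} fixes the notation and Section \ref{s3} contains the a priori estimates. Theorem \ref{T1} is proved in Section \ref{s4}. Section \ref{s5} joins the time windows and Section \ref{s6} proves Theorem \ref{T2}. Two known results are recalled in the Appendix.

\section{Notations and setting}\label{s2}
We put $a=\sqrt\theta$ and $\ep=a\sqrt\nu$. The average over $\T$ is $\av f$, and $(f,g)=\re\av{\bar fg}$. The norm of $H^m$, or of the corresponding weighted sequence space $\ell^2_m$, is $\|\cdot\|_m$, and $\|\cdot\|=\|\cdot\|_0$. The \emph{frequency} of $w\neq0$ is $N(w)=\|w\|_1/\|w\|$. Constants $c,C$ may change from line to line. An event holds \emph{with overwhelming probability} if for every $M$ it fails with probability at most $\nu^M$ for small $\nu$; the constants in its description may depend on $M$.

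We use the standard solution theory \cite{BGJ,GH}. Equation \eqref{LLG} has a pathwise unique global solution, whose derivative with respect to the initial datum solves the linearised equation. For data in $\mathcal X$ the solution lies in $C(\mathbb R_+;H^{s-1})\cap L^2_{\rm loc}(\mathbb R_+;H^s)$; this follows from Lemma \ref{mom} by the usual approximation of data and noise. The same lemma gives invariant measures on $\mathcal X$, by the Krylov--Bogoliubov argument as in \cite{G}. The filtration is $(\F_t)$.

\section{The equation in a parallel frame}\label{s3}
Let $e_1$ be a parallel unit tangent field along $u_t$, and put $e_2=u\times e_1$ and $e=e_1+ie_2$. Since $u$ is even, $e$ is even and periodic. It is unique up to a phase depending only on $t$. The Hasimoto variable $q=u_x\cdot e$ is odd and $e_x=-qu$ (see \cite{N} for the stochastic Hasimoto transform). We identify an even tangent field $v$ with the even complex function $w=i\,v\cdot e$. Multiplication of $w$ by a complex function, Fourier projections and Sobolev norms do not depend on the phase. Set
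\[
\Phi=\int_0^x\im(\bar qq_x),\qquad d\Theta=-\ep\int_0^xu\cdot\circ\,dW_x .
\]
The It\^o correction in $\Theta$ vanishes, so $\Theta$ is a martingale.

\begin{lemma}
The phase can be chosen so that $q$ and any solution $w$ of the linearised equation satisfy
\begin{align}
dq&=\big[(\nu+i)q_{xx}+i(\tfrac12|q|^2+\nu\Phi)q\big]dt+iq\circ d\Theta+i\ep\,e\cdot\circ\,dW_x,\label{q}\\
dw&=\big[(\nu+i)w_{xx}+Vw\big]dt+iw\circ d\Theta,\label{w}
\end{align}
where $Vw=\frac{\nu+i}2(|q|^2w+q^2\bar w)+i(\frac12|q|^2+\nu\Phi)w$.
\end{lemma}
\begin{proof}
In Stratonovich notation let $f=\partial_tu\cdot e=(\nu+i)q_x+i\ep e\cdot\dot W$ and $A=\partial_te_1\cdot e_2$. Commuting derivatives gives $\partial_tq+iAq=f_x$ and $A_x=-\im(\bar qf)$. We may therefore take $A=-\frac12|q|^2-\nu\Phi-\ep u\cdot\dot W-\dot\Theta$, which gives \eqref q. By the curvature formula on $\Sp$, the function $\tilde v=v\cdot e$ satisfies
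\[
\partial_t\tilde v+iA\tilde v=(\nu+i)\big(\tilde v_{xx}+\tfrac12|q|^2\tilde v-\tfrac12q^2\bar{\tilde v}\big)-i\ep(u\cdot\dot W)\tilde v .
\]
This is \eqref w.
\end{proof}
For $\nu=0$, equation \eqref q is the focusing equation
\begin{equation}\label{NLS}
\partial_tq=iq_{xx}+\tfrac i2|q|^2q
\end{equation}
and \eqref w is its linearisation. We write $\|V\|_\infty$ for the supremum norm of the real linear multiplier $V$, so that $\|V\|_\infty\le C\|q\|_1^2$.

\subsection{Moment bounds}
Let $Q=q/a$ and $m=s-2\geq5$, and let $\mathcal L$ be the generator of \eqref{LLG}.
\begin{lemma}\label{mom}
For every $p$ there is a function $G$ with $\|Q\|_m^p\le G\le C(1+\|Q\|_m)^C$ and
$\mathcal LG\le\nu(C-cG-c\|Q\|_{m+1}^2)$. The constants do not depend on $\nu,\theta$. Consequently
\begin{equation}\label{tail}
\PP\Big(\sup_{t\le T}\|Q_t\|_m\ge R\,\Big|\,\F_0\Big)\le C(1+\nu T)(1+\|Q_0\|_m)^CR^{-p},
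\end{equation}
and stationary solutions satisfy $\E\sup_{t\le2/\nu}\|Q_t\|_m^p\le C_p$ and $\E\|u\|_s^2\le C$. For $0\le\lambda\le c\nu$,
\begin{equation}\label{expm}
\E\Big[\exp\Big(\lambda\int_0^T\|Q_x\|^2dt\Big)\Big|\F_0\Big]\le\exp\big(C\lambda(T+\|Q_0\|^2/\nu)\big).
\end{equation}
\end{lemma}
\begin{proof}
The energy identity is $d\|Q\|^2=\nu(C-2\|Q_x\|^2)dt+dM$, with $d\av M\le C\nu\|Q\|^2dt$. Since $Q$ is odd, Poincar\'e's inequality applies. This gives \eqref{expm}, and the Lyapunov inequality for all powers of $1+\|Q\|^2$.

Give weight one to $q$ and to $\partial_x$. Equation \eqref{NLS} conserves a functional $H_m(q)=\|\partial^m_xq\|^2+\av{R_m}$, where $R_m$ is a sum of monomials of weight $2m+2$ and degree at least four \cite{FT}. By the Gagliardo--Nirenberg inequality, a monomial of weight $n$ and degree $d\ge2$, with at most $m+1$ derivatives on each factor, has $L^1$ norm at most
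\[
C\|Q\|_{m+1}^{(n-1-d/2)/(m+1)}(1+\|Q\|)^C .
\]
Let $\mathcal E=a^{-2}H_m(aQ)+C(1+\|Q\|^2)^C$. For large $C$ we have $\mathcal E\ge c\|Q\|_m^2$, by the same inequality with $m$ in place of $m+1$. The Schr\"odinger part of \eqref q conserves $\mathcal E$. The damping contributes $-2\nu\|\partial_x^{m+1}Q\|^2$ and $\nu$ times terms of two kinds: monomials with $n=2m+4$ and $d\ge4$, and monomials of weight $2m+2$ multiplied by $\|\Phi\|_\infty\le C\|Q\|\|Q\|_1$. Derivatives of $u$ and $e$ are polynomials in $q$ and its derivatives with bounded coefficients. Hence the noise contributes $\nu$ times terms of weight at most $2m+2$, and a quadratic variation at most $C\nu\mathcal E^2dt$.

Apart from the dissipation, each term carries a power of $\|Q\|_{m+1}$ at most $(2m+1)/(m+1)<2$. Young's inequality and interpolation give
\[
\mathcal L\mathcal E^p\le\nu\big(-\mathcal E^p-c\,\mathcal E^{p-1}\|Q\|_{m+1}^2+C(1+\|Q\|)^C\big).
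\]
We obtain $G$ by adding a large multiple of a high power of $1+\|Q\|^2$. The consequences follow from the supermartingale inequality, stationarity, and $\|u\|_s\le C\|q\|_{m+1}+C(1+\|q\|_m)^C$.
\end{proof}

\subsection{Pathwise bounds for the linearised flow}
For a time interval $I$ put
\[
[\Theta]_I=\sup_{t,t'\in I}\frac{\|\Theta_t-\Theta_{t'}\|_{C^2}}{|t-t'|^{1/4}},\qquad \K_I=2+\nu^{-1}+|I|+\sup_I\|V\|_\infty+[\Theta]_I .
\]
In the stationary regime, Lemma \ref{mom} and Kolmogorov's criterion give $\E\K_I^p\le C_p\nu^{-Cp}$ for $|I|\le1/\nu$. For $|I|\le1$ they give $\E(\sup_I\|V\|_\infty+[\Theta]_I)^p\le C_pa^p$. The noise in \eqref w preserves $|w|$, so
\begin{equation}\label{en}
\Big|\log\frac{\|w_t\|}{\|w_r\|}+\nu\int_r^t(N(w)^2-1)\Big|\le\int_r^t\|V\|_\infty .
\end{equation}
With $\vartheta=\Theta_t-\Theta_r$, the function $\tilde w=e^{-i\vartheta}w$ solves the random PDE
\begin{equation}\label{gauge}
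\partial_t\tilde w=(\nu+i)\tilde w_{xx}+\mathcal B\tilde w,\qquad \mathcal B=(\nu+i)(2i\vartheta_x\partial_x+i\vartheta_{xx}-\vartheta_x^2)+e^{-i\vartheta}Ve^{i\vartheta}.
\end{equation}
The adjoint flow has the same form, backwards in time and with $\nu-i$ in place of $\nu+i$.

\begin{lemma}\label{freq}
Let $\K=\K_{[r,t]}$ and $0\ne g\in H^1$. Then $N(J_{r,t}g)+N(J^*_{r,t}g)\le C(N(g)+\K^C)$. If $\int_r^t\|V\|_\infty\le1$, then also $\|J_{r,t}g\|_1\le\K^C\|g\|_1$ and $\|J_{r,t}g-g\|\le\K^C|t-r|^{1/4}\|g\|_1$.
\end{lemma}
\begin{proof}
Use \eqref{gauge} on consecutive intervals of length $\delta=\K^{-10}$. The classical computation for the Dirichlet quotient gives
\[
\frac d{dt}N(\tilde w)^2\le\frac{\|\mathcal B\tilde w\|^2}{2\nu\|\tilde w\|^2}\le C\nu^{-1}\K^2\big(\delta^{1/2}N(\tilde w)^2+1\big).
\]
Passing from $\tilde w$ to $w$ changes $N$ by at most one. Since $\nu^{-1}\K^2\delta^{1/2}|t-r|\le1$, Gronwall's lemma proves the first claim. The second follows from \eqref{en}. For the third, bound $\partial_t\tilde w$ in $H^{-1}$ and interpolate.
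\end{proof}

\begin{lemma}\label{gauss}
Let $g=\sum_{k\ge0}(1+k)^{-1}\xi_k\cos(kx)$, with standard complex Gaussians $\xi_k$ independent of each other and of $(u_0,W)$. Then $\chi\le\liminf_tt^{-1}\E\log\|J_{0,t}g\|$.
\end{lemma}
\begin{proof}
For a fixed operator $J$, testing against an almost maximising covector gives $\E\log\|Jg\|\ge\log\|J\|_{H^1\to L^2}-C$. The energy estimate for \eqref w and Lemma \ref{freq} show that $\log^+\|J_{0,1}\|_{L^2\to H^1}$ is integrable. Conclude by stationarity and $J_{0,t+1}=J_{1,t+1}J_{0,1}$.
\end{proof}

\section{Synchronisation for weak noise}\label{s4}
In this section $\nu$ is fixed, constants may depend on it, and $a\to0$. Let $O_t$ be the rotation generated by the noise $\ep\av W$. Then $O_t^{-1}u_t$ solves \eqref{LLG} with profiles $g_j-\av{g_j}$ and Brownian motions $\int O^{-1}dB^j$. This changes neither distances nor norms of $Q$, so we assume $\av{g_j}=0$. Define
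\[
K_{jl}(t)=\av{g_j\,e^{(\nu+i)t\partial_x^2}g_l},\qquad \alpha_1=\sum_{j,l}\int_0^\infty(\re K_{jl})^2dt,\qquad\alpha_2=\sum_{j,l}\int_0^\infty(\im K_{jl})^2dt .
\]
If $g_j\ne0$, then $\re K_{jj}(0)\ne0$ and $\im K_{jj}'(0)\ne0$. Hence $\alpha=\min(\alpha_1,\alpha_2)>0$.

Write $u=\av u+\phi$. Let $n=\av u/\lambda(|\av u|)$, where $\lambda$ is smooth, positive, constant near $0$, and equal to the identity on $[1/2,1]$. For two solutions put
\[
d=u-u',\qquad\delta=n-n',\qquad\psi=\phi-\phi',\qquad \D^2=|\delta|^2+a\|\psi\|^2 .
\]
Since $|\av u|^2=1-\|\phi\|^2$, we have $\|d\|\le C(|\delta|+\|\psi\|)$. Thus $c\sqrt a\|d\|\le\D\le C\|d\|$.

\begin{proposition}\label{two}
Let $T=a^{-3/2}$ and $\ell=\max(\log,-2)$. For small $a$ and deterministic $u_0\ne u_0'$ in $\mathcal X$,
\[
\E\,\ell(\D_T^2/\D_0^2)\le-\alpha\ep^4T+a^3(1+\|Q_0\|_m+\|Q_0'\|_m)^C .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: stability.} The drift of $d$ is $\partial_x(u\times d_x+d\times u_x')+\nu d_{xx}+\nu(|u_x|^2u-|u_x'|^2u')$, and the noise preserves $|d|$. Therefore
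\begin{equation}\label{lip}
\tfrac d{dt}\|d\|^2\le-\nu\|d_x\|^2+Ca^2(\|Q_x\|^2+\|Q_x'\|^2)\|d\|^2 .
\end{equation}
Let $R=a^{-\gamma}$ with $\gamma>0$ small, and let $\gamma'>0$ be much smaller. If $\|Q_0\|_m$ or $\|Q'_0\|_m$ exceeds $a^{-\gamma'}$, the claim follows from \eqref{lip} and \eqref{expm} with a large $C$. Assume that neither does.

We stop when $\|Q\|_m$ or $\|Q'\|_m$ reaches $R$. By \eqref{tail} this happens before $T$ with probability at most $a^{200}$. By \eqref{lip} and \eqref{expm}, any fixed moment of $\sup_{t\le T}\|d_t\|/\|d_0\|$ is bounded. So stopping changes $\delta_T$ and $\psi_T$ by at most $a^{10}\D_0$ in $L^6(\Omega)$, which is absorbed in all errors below. We write $X\lesssim Y$ or $X=O(Y)$ if the $L^p(\Omega)$ norms of $X$ are at most $C_pR^CY$, and we choose $\gamma$ so that the factors $R^C$ are at most $a^{-1/100}$.

Let $P_n$ be the projection on $n^\perp$ and $\varpi=\sum_jg_j^2$. In It\^o form,
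\[
d\av u=\av{(\nu|u_x|^2-\ep^2\varpi)u}dt+\ep\av{\phi\times dW},\qquad dn=\frac{\ep}{|\av u|}P_n\av{\phi\times dW}+G\,dt .
\]
Here $G$ is the sum of $|\av u|^{-1}P_n\av{(\nu|u_x|^2-\ep^2\varpi)\phi}$ and of $\ep^2$ times a term quadratic in $\phi$. Hence $|G|\le CR^Ca^3$ and $|G-G'|\le CR^C(a^3|\delta|+a^2\|\psi\|_1)$. From $\|\psi\|^2=\|d\|^2-|\av d|^2$ and \eqref{lip} we get
\[
d\|\psi\|^2\le(-c\|\psi\|_1^2+Ca^2R^2|\delta|^2)dt+dM,\qquad d\av M\le Ca^2\|\psi\|^2(|\delta|^2+\|\psi\|^2)dt .
\]
Put $r=|\delta_0|$ and $x=\|\psi_0\|$, and let $\bar\delta$ be the $L^p(\Omega)$ norm of $\sup_t|\delta_t|$. By Gronwall's lemma, $\|\psi_t\|$ and $(\int_t^{t+1}\|\psi\|_1^2)^{1/2}$ are $O(e^{-ct}x+a\bar\delta)$. The equation for $n$ then gives $\sup_t|\delta_t-\delta_0|\lesssim ax+a^2\sqrt T\bar\delta+a^3T\bar\delta$. Thus $\bar\delta\lesssim r+ax$, and
\begin{equation}\label{st}
\begin{gathered}
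\|\psi_t\|\lesssim e^{-ct}x+a(r+ax),\qquad|\delta_t-\delta_0|\lesssim ax+a^{5/4}r,\\
\int_0^T|G-G'|\,dt\lesssim a^2x+a^{3/2}r,\qquad|n_t-n_0|\lesssim a^{5/4}.
\end{gathered}
\end{equation}

\emph{Step 2: the leading term.} For $n\in\Sp$ let $d\phi^n=(\nu+n\times)\phi^n_{xx}dt+\ep n\times dW$ with $\phi^n_0=0$, and set
\[
Y(n)=\ep\int_0^TP_n\av{\phi^n\times dW}=\ep^2\sum_{j,l}\int_0^T(n\cdot dB_t^j)\int_0^t\big[\re K_{jl}\,P_n+\im K_{jl}\;n\times\big](t-t')\,dB^l_{t'} .
\]
The remainder $\zeta=\phi-\phi^{n_0}$ starts from $\phi_0$. It solves the linear equation with operator $(\nu+n_0\times)\partial_x^2$, forced by the mean-free part of
\[
\big[(u-n_0)\times\phi_{xx}+(\nu|u_x|^2-\ep^2\varpi)u\big]dt+\ep(u-n_0)\times dW .
\]
The semigroup decays like $e^{-\nu t}$ on mean-free functions, and $\|u-n_0\|_3\lesssim a$. So $\|\zeta_t\|\lesssim ae^{-ct}+a^2$. By \eqref{st}, $\|d_t-\delta_0\|\lesssim e^{-ct}x+a(r+x)$. Subtracting the equations for $\zeta$ and $\zeta'$ produces the extra forcing $\delta_0\times\zeta'_{xx}$, and Duhamel's formula in $H^{-2}$ gives
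\[
\|\zeta_t-\zeta_t'\|_{-2}\lesssim e^{-ct}(x+ar)+a^2(r+x).
\]
By \eqref{st} the matrix $P_n/|\av u|-P_{n_0}$ is $O(a^{5/4})$, and it differs from its primed version by $O(ax+a^{5/4}r)$. We insert these bounds in the equation for $n$ and use the Burkholder--Davis--Gundy inequality:
\begin{equation}\label{lead}
n_T-n_0=Y(n_0)+O(a^{3/2}),\qquad\delta_T-\delta_0=Y(n_0)-Y(n_0')+O(ax+a^{3/2}r).
\end{equation}
For $n,n'\in\Sp$ with $n\cdot n'=z$, the It\^o isometry gives
\begin{equation}\label{cov}
\begin{aligned}
\E\,Y(n)\cdot Y(n')&=\ep^4T\,z\,[\tilde\alpha_1(1+z^2)+2\tilde\alpha_2z],\\
\E\,(n'\cdot Y(n)+n\cdot Y(n'))^2&=2\ep^4T(1-z^2)[\tilde\alpha_1(1-z^2)+\tilde\alpha_2(1-z)],
\end{aligned}
\end{equation}
where $\tilde\alpha_i=\alpha_i+O(1/T)$ does not depend on $n,n'$.

\emph{Step 3: the mean.} Let $b(u_0)=\E(n_T-n_0)$. The law of the noise is rotation invariant, so $b(Ou_0)=Ob(u_0)$ for $O\in SO(3)$. For a constant map $n$ this forces $b(n)=-\beta n$. By \eqref{lead} and \eqref{cov},
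\[
\beta=\tfrac12\E|n_T-n|^2+O(a^{10})=(\alpha_1+\alpha_2)\ep^4T+O(a^{11/4}).
\]
If $n_0=n_0'$, then \eqref{st} gives $|b(u_0)-b(u_0')|\lesssim a^2x$. In particular $b(u_0)=-\beta n_0+O(a^3)$. In general choose $O$ with $On_0=n_0'$ and $\|I-O\|\le r$, so that $\|O\phi_0-\phi_0'\|\lesssim x+ar$. Then
\[
\E(\delta_T-\delta_0)=(I-O)b(u_0)+b(Ou_0)-b(u_0')=-\beta\delta_0+O(a^3r+a^2x).
\]

\emph{Step 4: conclusion.} Divide $\delta,\psi,r,x$ by $\D_0$, so that $r^2+ax^2=1$. Put $Y=(Y(n_0)-Y(n_0'))/\D_0=O(a^{5/4})$ and $X=\D_T^2/\D_0^2-1$. By \eqref{st}, \eqref{lead} and Step 3, the errors in $\E X$ are $O(a^{11/4}+a^2x+a^2x^2)$. Young's inequality gives
\[
\E X\le-\tfrac12ax^2-2\beta r^2+\E|Y|^2+O(a^{11/4}).
\]
If $ax^2\ge a^{9/4}$, we use $\ell(1+X)\le X$ and obtain the bound $-a^{9/4}/4$. This suffices, because $\ep^4T=\nu^2a^{5/2}$.

Otherwise $r^2=1-O(a^{9/4})$ and $X=2\delta_0\cdot Y+O(a^{3/2})$. We use $\ell(1+X)\le X-X^2/2+X^3/3$ and \eqref{cov} with $z=n_0\cdot n_0'$. Up to $O(a^{11/4})$, the expectation is at most
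\begin{align*}
-2\beta+\E|Y|^2-2\E(\delta_0\cdot Y)^2&=\ep^4T\big[\alpha_1\big(-2+(2+z+z^2)-(1+z)^2\big)+\alpha_2\big(-2+2(1+z)-(1+z)\big)\big]\\
&=-\ep^4T\,[\alpha_1(1+z)+\alpha_2(1-z)]\le-2\alpha\ep^4T .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The variables $\ell(\D^2_{(j+1)T}/\D^2_{jT})$ are bounded in $L^2(\Omega)$, by \eqref{lip} and Lemma \ref{mom}. By the strong law for martingales we may replace them, in Ces\`aro averages, by their conditional expectations. The same law and the Lyapunov inequality of Lemma \ref{mom} show that the Ces\`aro averages of any power of $\|Q_{jT}\|_m$ have an upper limit bounded independently of $a$. Hence a.s.
\[
\limsup_j(jT)^{-1}\log\D^2_{jT}\le-\alpha\ep^4+Ca^3/T\le-\alpha\ep^4/2 .
\]
Intermediate times are controlled by \eqref{lip} and the Borel--Cantelli lemma.

Now let $u_0'\to u_0$ in a direction $v$. By Fatou's lemma, Proposition \ref{two} also holds for $J_{0,T}v$, with $\D^2$ replaced by the equivalent squared norm $|Dn(u)v|^2+a\|v-\av v\|^2$. It extends to $v\in L^2$ by density. Summing over windows and using Lemma \ref{gauss} gives $\chi\le-\alpha\ep^4/4$.
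\end{proof}

\section{Anti-concentration of the linearised flow}\label{s5}
From now on Assumption \ref{A2} holds, $\theta\in[\nu^{1-\kappa},\nu^\kappa]$, $\nu$ is small and $u$ is stationary. Constants do not depend on $\nu$, $\theta$ or the invariant measure. Note that $\ep\ge\nu$.

\subsection{Shifting the noise along the solution}
Fix $t_1\in(0,1]$. Let $v$ be an $\F_0$-measurable tangent field along $u_0$. Let $\xi$ be a tangent field along $u_{t_1}$ which is a measurable function of the path $u$ and of $(W_t-W_{t_1})_{t\ge t_1}$. Assume $\|v\|=\|\xi\|=1$. Let $\mathcal G_\eta$ be the event that $\int_0^{t_1}\|V\|_\infty\le1$, that $\K_{[0,t_1]}+N(v)\le1/\eta$, and that
\begin{equation}\label{nd}
\big|(\xi,\;c_2J_{t_1/2,t_1}\,c_1J_{0,t_1/2}\,c_0v)\big|\ge\eta
\end{equation}
for some even complex functions $c_0,c_1,c_2$ with $\|c_j\|_1\le1$.

\begin{lemma}\label{anti}
For every $M$ there is $C_M$ such that, for $\eta\le\min(\nu,t_1)$,
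\[
\PP\big(\mathcal G_\eta\cap\{|(\xi,J_{0,t_1}v)|\le\eta^{C_M}\}\big)\le\eta^M .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the shifts.} For a deterministic real function $\varphi(t,x)$, even in $x$ and supported in $t\le t_1$, let
\[
\mathcal T_\varphi W=W-\ep^{-1}\int_0^\cdot\varphi u\,dt .
\]
Since $u\times u=0$, the process $u$ also solves \eqref{LLG} with noise $\mathcal T_\varphi W$. Hence $u$, $\|V\|_\infty$ and $\xi$ are unchanged, and $\mathcal T_\varphi\mathcal T_{\varphi'}=\mathcal T_{\varphi+\varphi'}$. In the frame attached to $W$, equation \eqref w acquires the term $i\varphi w\,dt$.

The Cameron--Martin space of $W_1$ consists of the even functions in $H^s$, and $\E\|u\|_s^2\le C$. By Girsanov's theorem and Pinsker's inequality, the shift changes the joint law of the noise and the data at time $0$ by at most
\begin{equation}\label{tv}
C\ep^{-1}\Big(\int\|\varphi_t\|_{C^s}^2dt\Big)^{1/2}
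\end{equation}
in total variation.

Let $F=(\xi,J_{0,t_1}v)$. Take $\varphi_j=\delta^{-1}1_{I_j}(t)\cos(k_jx)$ for $j=1,\dots,d$, with disjoint ordered intervals $I_j$ of length $\delta$. Put $F(\lambda)=F\circ\mathcal T_{\sum\lambda_j\varphi_j}$ and $F_j=\partial_{\lambda_1}\cdots\partial_{\lambda_j}F(0)$. By Duhamel's formula, $F_d$ is the average over $t_j'\in I_j$ of the expression obtained from $F$ by inserting the factor $i\cos(k_jx)$ at time $t_j'$. If $\int_0^{t_1}\|V\|_\infty\le1$, all propagators have norm at most $3$ for real $\lambda$. Then $F(\lambda)$ and all its derivatives are bounded by $3$.

\emph{Step 2: one derivative is not small.} Work on $\mathcal G_\eta$. Truncate the cosine series of each $c_j$ at frequency $\eta^{-4}$. The uniform error is at most $C\eta^2$, and the coefficients have bounded $\ell^1$ norm. So \eqref{nd} holds with $c\eta$ in place of $\eta$ for three multipliers of the form $i\cos(kx)$ or $-\cos(kx)=i\cos(kx)\cdot i$.

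These are $d\le6$ factors of the type in Step 1, inserted at the times $0,t_1/2,t_1$. Spread them over adjacent intervals of length $\delta=\eta^C$ next to these times. By Lemma \ref{freq} the error is at most $\eta^2$ if $C$ is large. Thus $|F_d|\ge\eta^2$ for one member of a deterministic family of at most $\eta^{-25}$ tuples $(\varphi_1,\dots,\varphi_d)$.

\emph{Step 3: a sublevel estimate.} Fix a tuple; the induction below is as in \cite{CCW}. For large $L$ put $\eta_d=\eta^2$ and $\eta_{j-1}=\eta_j^3\eta^{2L}$. If $|F|\le\eta_0$ and $|F_d|\ge\eta_d$, then for some $j$ the event
\[
A_j=\Big\{|F_{j-1}|\le\eta_{j-1},\ \ |F_j|\ge\eta_j,\ \ \int_0^{t_1}\|V\|_\infty\le1\Big\}
\]
occurs. Shift by $\lambda\varphi_j$ with $|\lambda|\le\lambda_0=\eta_j^2\eta^L$. If one shifted sample lies in $A_j$, then $|F_j|\ge\eta_j/2$ for all these $\lambda$. Since $F_j=\partial_\lambda F_{j-1}$, the proportion of $\lambda$ for which the shifted sample lies in $A_j$ is at most $2\eta_{j-1}/(\eta_j\lambda_0)=2\eta^L$. Averaging over $\lambda$ and using \eqref{tv}, we get $\PP(A_j)\le2\eta^L+\eta^{L-C}$. Sum over $j$ and over the tuples, and take $L$ large.
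\end{proof}

\subsection{Frequency of a transported vector}
In the rest of the paper $v_t=J_{0,t}v_0$, where $v_0$ is a parallel unit field along $u_0$.

\begin{lemma}\label{ftail}
There is $C_0$ such that, for every $M$ and small $\nu$, we have $\PP(N(v_t)>x)\le C_Mx^{-M}$ for all $t\ge0$ and $x\ge\nu^{-C_0}$.
\end{lemma}
\begin{proof}
Consider a time window of length one, relabelled $[0,1]$, and let $v$ be the normalised vector at its start. Suppose $N(v)\le x^2$ and $\K=\K_{[0,1]}\le x^\beta$, with a small fixed $\beta$. Put $t_1=x^{-1/2}$ and let $\xi$ be a parallel unit field along $u_{t_1}$, that is, a constant in the frame.

The $H^1$ energy estimate for the adjoint of \eqref{gauge} shows that $g=J_{0,t_1}^*\xi$ differs from $\xi$ by at most $\K^Ct_1^{1/4}$ in $H^1$. So $|g|\ge1/2$ everywhere. The choice $c_0=g\bar v$, $c_1=c_2=1$ gives the value $\av{|g|^2|v|^2}\ge1/4$ in \eqref{nd}. After normalising $c_0$, we see that $\mathcal G_\eta$ occurs for $\eta=x^{-3}$.

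By Lemma \ref{anti}, outside an event of probability $x^{-M}$ we have $\|J_{0,t_1}v\|\ge x^{-C}$. By \eqref{en}, the frequency then satisfies $N^2\le Cx^{1/2}\nu^{-1}\log x$ at some time before $t_1$. Lemma \ref{freq} gives $N(J_{0,1}v)\le x$. If $C_0$ is large, then $\PP(\K>x^\beta)\le x^{-M}$. We have proved that
\[
\PP(N(v_t)>x)\le\PP(N(v_{t-1})>x^2)+2x^{-M}\qquad(t\ge1).
\]
Iterate, and use Lemma \ref{freq} for $t\le1$.
\end{proof}

\subsection{Joining two time windows}
Let $\Pi$ be the projection on the frequencies $|k|\le1/\nu$. Fix $t_1=2\nu/L_0$, where $L_0$ is a large absolute constant chosen in the next proof.

\begin{proposition}\label{join}
For $r\ge0$ and $r+t_1\le t\le r+1/\nu$, with overwhelming probability and uniformly in $r,t$,
\[
\|v_t\|\ge\nu^C\,\|\Pi J_{r+t_1,t}\|\,\|v_r\| .
\]
\end{proposition}
\begin{proof}
Relabel $r$ as $0$ and put $v=v_r/\|v_r\|$. Choose measurably a unit vector $\zeta$ in the range of $\Pi$ that maximises $\|J^*_{t_1,t}\zeta\|$, and let $\xi$ be $J^*_{t_1,t}\zeta$ normalised. Then
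\[
\|J_{0,t}v\|\ge\|\Pi J_{t_1,t}\|\,|(\xi,J_{0,t_1}v)| .
\]
By Lemmas \ref{freq} and \ref{ftail}, with overwhelming probability $N(v)+N(\xi)\le\nu^{-C}$ and $\sup_{[0,t_1]}\|V\|_\infty+[\Theta]_{[0,t_1]}\le1$. By Lemma \ref{anti} it suffices to verify \eqref{nd} on this event, with $\eta=\nu^C$.

By a partition of unity there are $x_0\in[0,\pi]$ and an even $\psi\ge0$, supported within $\nu^3$ of $\pm x_0$, with $\|\psi\|_1\le\nu^{-C}$ and $\av{\psi|v|^2}\ge c\nu^3$. Let $c_0=\psi\bar v/\av{\psi|v|^2}$. Then $h=c_0v$ is nonnegative with mean one. Put $t_2=t_1/2$ and $\omega=(\nu+i)t_2$. Since $\|\partial_x^je^{(\nu+i)t'\partial_x^2}h\|\le C(\nu t')^{-1/4-j/2}$, Duhamel's formula for \eqref{gauge} gives
\[
\|e^{-i\vartheta}J_{0,t_2}h-e^{\omega\partial_x^2}h\|\le C\int_0^{t_2}\big[t'^{1/4}(\nu t')^{-3/4}+(\nu t')^{-1/4}\big]dt'\le C\nu^{-1/4}.
\]
Up to an error $C\nu^{3/2}$ in $L^2$,
\[
e^{\omega\partial_x^2}h(y)=\pi(4\pi\omega)^{-1/2}\sum_{x'\in\pm x_0+2\pi\mathbb Z}e^{-(y-x')^2/4\omega},\qquad\re\frac1\omega=\frac{L_0}{1+\nu^2}.
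\]
Let $y\in I=[\frac{\pi-1}2,\frac{\pi+1}2]$. By symmetry we may assume $x_0\le\pi/2$. The terms $x'=\pm x_0$ add up to $e^{-(y-x_0)^2/4\omega}(1+e^{-x_0y/\omega})$.

The last bracket has modulus at least $\sin(1/20)$ whenever $y\im(x_0/\omega)$ is at distance at least $1/20$ from $\pi+2\pi\mathbb Z$. This holds on all of $I$ if $|\im(x_0/\omega)|\le1$, and on three quarters of $I$ otherwise. Moreover $|y-x_0|<2.1$, while $|y-x'|>2.6$ for all other $x'$. So the other terms are negligible if $L_0$ is large. By Chebyshev's inequality, $|J_{0,t_2}h|\ge c\nu^{-1/2}$ on two thirds of $I$.

The same argument for the adjoint flow gives $c_2$ such that $g=J^*_{t_2,t_1}(\bar c_2\xi)$ satisfies $|g|\ge c\nu^{-1/2}$ on two thirds of $I$. With $c_1=g\,\overline{J_{0,t_2}h}$, the left side of \eqref{nd} is $\av{|g|^2|J_{0,t_2}h|^2}\ge c$. By Lemma \ref{freq}, $\|c_j\|_1\le\nu^{-C}$ for $j=0,1,2$. Normalising the $c_j$ finishes the proof.
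\end{proof}

\section{The Lyapunov exponent for weak damping}\label{s6}
\subsection{The linearised flow in Birkhoff coordinates}
Put
\[
\tau=\nu^{-1/3}\theta^{-2/3},\qquad\rho=(\nu/\theta)^{1/3},\qquad\varrho=\nu^{\kappa/4}.
\]
Then $\nu\tau=\rho^2$, $a^2\tau=1/\rho$, $\rho\ge\nu^{1/3}$ and $a,\rho\le\nu^{\kappa/3}$. We use the time $\sigma=t/\tau$ and stop when $\|Q\|_5$ reaches a level $R\in[1,\nu^{-c_1}]$. The constant $c_1>0$ is so small that all errors $C\nu^{\kappa/3}R^C$ below are at most $\varrho$. With the Birkhoff map $\Psi$ and the frequencies $\omega_k$ of Theorem \ref{birk}, define for $k\in\mathbb Z$
\[
Z=\Psi(q)/a,\quad I_k=|Z_k|^2,\quad y=D\Psi(q)w,\quad \bar Z_ky_k=\rho P_k+iX_k,\quad f^2=\|y\|^2+\|P\|_3^2,
\]
with $P_k,X_k$ real. Thus $c\|w\|\le f\le CR\|w\|/\rho$. Let $b_k=|k|h_{|k|}/2$. We write $\mathcal O_j(x)$ for an It\^o differential whose drift and Hilbert--Schmidt diffusion coefficient are at most $Cx$ in $\ell^2_j$.

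\begin{lemma}\label{eqs}
There are complex martingales $\beta_k$ with $d\av{\beta_k,\beta_k}=0$ and $d\av{\beta_k,\bar\beta_k}=2b_k^2d\sigma$, orthogonal for different $|k|$, such that
\begin{align}
dZ_k&=-(i\tau\omega_k+\rho^2k^2)Z_kd\sigma+\rho\,d\beta_k+\mathcal O_3(\rho\varrho),\label{Z}\\
dy_k&=-i\tau\omega_ky_kd\sigma-iZ_kP_kd\sigma+\rho^2(D\Psi(q)w_{xx})_kd\sigma+\mathcal O_0(\varrho f),\label{y}\\
dP_k&=\re(y_k\,d\bar\beta_k)+\mathcal O_3(\varrho f).\label{P}
\end{align}
The drift of the error in \eqref Z is at most $C\rho^2\varrho$.
\end{lemma}
\begin{proof}
Apply It\^o's formula to $\Psi(q)$. The Schr\"odinger part of \eqref q gives the rotation by $\omega_k$. In the remaining terms we replace $D\Psi$ by the Fourier transform and $e(x)$ by $e(0)$, with relative errors at most $aR^C$. The terms containing $\Phi$ or $\Theta$ and the It\^o corrections have the same relative size. The $k$-th Fourier coefficient of $ie(0)\cdot dW_x$ is $\pm b_ke(0)\cdot dB^{|k|}$. Since $e\cdot e=0$ and $e\cdot\bar e=2$, this proves \eqref Z.

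For $y$, the Schr\"odinger parts of \eqref q and \eqref w give the linearisation of $\dot z_k=-i\omega_kz_k$. In time $\sigma$ this is $-i\tau\omega_ky_k-2iZ_k\sum_j\Omega_{kj}P_j$. As $q$ is odd and $w$ is even, $\sum_jP_j=(q,w)/(a\rho)=0$. By \eqref{Om}, $2\sum_j\Omega_{kj}P_j$ therefore equals $P_k$ up to a real error at most $Ca^2R^2(1+k^2)\|P\|_3$. Apart from $\rho^2D\Psi w_{xx}$, all other terms have drift at most $C\rho^2R^C\|y\|$ and diffusion coefficient at most $C\rho aR^C\|y\|$ in $\ell^2$. This proves \eqref y.

In $\re(\bar Z_ky_k)$ the Schr\"odinger terms cancel exactly. The two terms with second derivatives contribute at most $C\rho^2\|Z\|_5\|y\|$ in $\ell^2_3$, because $D\Psi$ is bounded on $H^{-2}$. Dividing by $\rho$ gives \eqref P.
\end{proof}

Let $A\subset[-k_0,k_0]$ and $\delta\in(0,1]$. Put $B=\mathbb Z\setminus A$ and $f_B^2=\|1_By\|^2+\delta^2\|1_BP\|_3^2$. The operator $D\Psi$ is within $CaR$ of the Fourier transform on $H^{\pm1}$, so
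\[
(1_By,D\Psi w_{xx})\le-\|1_By\|_1^2+\|y\|^2+CaR\|1_By\|_1\|y\|_1\le C(1+k_0^2)\|y\|^2 .
\]
Hence, for a local martingale $M$,
\begin{equation}\label{fB}
\begin{gathered}
df_B^2\le C\big(\delta^{-1}\sup\nolimits_B|Z_k|+\delta^2\big)f_B^2d\sigma+C(1+k_0^2)\varrho f^2d\sigma+dM,\\
d\av M\le Cf_B^2(f_B^2+\varrho^2f^2)d\sigma .
\end{gathered}
\end{equation}
For $A=\emptyset$ and $\delta=1$ this gives
\begin{equation}\label{f}
d\log f\le CR\,d\sigma+dM,\qquad d\av M\le C\,d\sigma .
\end{equation}

\subsection{Estimates on one window}
Fix $K\ge1$, and put $S=K\log(1/\nu)$ and $T=\tau S$. Note that $\nu T\to0$.

\begin{lemma}\label{rough}
Let $\Delta=\log(\|v_{r+T}\|/\|v_r\|)$. For small $\nu$ we have $\E\Delta^2\le CS^2$, uniformly in $r$. The bound holds for $\Delta^+$ also if $v_r$ is replaced by any $\F_r$-measurable vector in $H^1$.
\end{lemma}
\begin{proof}
Let $R^*=1+\sup_{[r,r+T]}\|Q\|_5$. We show that $|\Delta|\le CR^*S$ with overwhelming probability. This suffices: $R^*$ has bounded moments, and by \eqref{en} and Lemma \ref{ftail} we have $\E\Delta^4\le\nu^{-C}$. For $\Delta^+$ the last bound needs only \eqref{en}.

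By a union bound it is enough to work on the event $R^*\le R$, for each integer $R\le\nu^{-c_1}$, and to prove $|\Delta|\le CRS$ there. The upper bound follows from \eqref f and the exponential martingale inequality.

For the lower bound, divide the window into $\lceil KR/c_2\rceil$ equal pieces, with a small $c_2$. By Proposition \ref{join} it suffices to show that $\|\Pi J_{r'+t_1,r''}\|\ge c$ for each piece $[r',r'']$. Start \eqref w at time $r'+t_1$ from $w=1$. By \eqref f, $f$ grows on the piece by a factor at most $a^{-1/2}$, outside an event of probability $\nu^{c/c_2}$. So $\|w\|\le CRa^{-1/2}/\rho$.

Let $v$ be the corresponding tangent field. Its mean satisfies
\[
d\av v=\nu\av{|u_x|^2v+2(u_x\cdot v_x)u}dt+\ep\av{v\times\circ\,dW}.
\]
In time $\sigma$, after an integration by parts, the drift and the diffusion coefficient are at most $C\rho aR\|w\|\le CR^2a^{1/2}$. Initially $|\av v|\ge3/4$, since $v$ is parallel along a short curve. Hence $|\av v|\ge1/2$ at time $r''$ with overwhelming probability. Finally $|\av v|\le C\|w\|_{-1}\le C\|\Pi w\|+C\nu\|w\|$, and $\nu\|w\|=o(1)$.
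\end{proof}

Define $\rr=\gamma_0\sup_k(b_k^2I_k)^{1/3}$ if $\|Q\|_5<\nu^{-c_1}$, and $\rr=0$ otherwise.

\begin{lemma}\label{law}
As $\nu\to0$, $\rr$ converges in law, with all moments, to $\gamma_0\max_{k\ge1}(k^2h_k^4E_k/16)^{1/3}$.
\end{lemma}
\begin{proof}
Apply It\^o's formula and \eqref Z to a monomial $F$ in $I_1,\dots,I_n$, for $0\le t\le1/\nu$ and with $R=\nu^{-c_1}$. By stationarity and Lemma \ref{mom},
\[
\E\sum_{k=1}^n\big[(2b_k^2-2k^2I_k)\partial_kF+2b_k^2I_k\partial_k^2F\big]\to0,
\]
where we set $I_k=0$ if $\|Q\|_5\ge R$. By induction on the degree, the moments of the $I_k$ converge to those of independent exponential variables with means $b_k^2/k^2=h_k^2/4$. Since $q$ is odd, $|I_{-k}-I_k|\le C\varrho$. Large $k$ are controlled by $I_k\le Ck^{-10}\|Q\|_5^2$.
\end{proof}

\begin{lemma}\label{sharp}
Let $\delta'>0$ and $T'\in[T-1,T]$, and evaluate $\rr$ at time $r$. With probability tending to one,
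\[
\log\|\Pi J_{r,r+T'}\|\ge(\rr-\delta')S .
\]
Uniformly over $\F_r$-measurable unit vectors $v\in H^1$, with probability tending to one,
\[
\log\|J_{r,r+T'}v\|\le(\rr+\delta')S+\log(1/\nu).
\]
\end{lemma}
\begin{proof}
Let $r=0$ and $S'=T'/\tau$. Fix a large $R$ and a small $\delta$, on which constants may now depend, except for $C_1$ below. Let $A=\{k:|Z_k(0)|\ge\delta^3\}$. Up to an event of arbitrarily small probability, $\|Q\|_5<R$ on the window. Then $A\subset[-k_0,k_0]\setminus\{0\}$ with $k_0=k_0(R,\delta)$. By \eqref Z and $\rho^2S\to0$, with probability tending to one the $I_k$ with $|k|\le k_0$ change by $o(1)$, and $\sup_B|Z_k|\le2\delta^3$ on the window.

For $k\in A$, Lemma \ref{eqs} gives
\[
dX_k=-I_kP_kd\sigma+\mathcal O(\varrho f),\qquad dP_k=\re(y_kd\bar\beta_k)+\mathcal O(\varrho f).
\]
The martingale $\int\re(y_kd\bar\beta_k)$ has quadratic variation $b_k^2I_k^{-1}(X_k^2+\rho^2P_k^2)d\sigma$. Put $r_k=(b_k^2I_k(0))^{1/3}$. Up to small errors, the pair $(X_k,-I_k(0)P_k/r_k)$ thus solves the system of Lemma \ref{nil}, run at speed $r_k$. With the function $\mathsf N$ of that lemma, set
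\[
f_k=\mathsf N\big(X_k,-I_k(0)P_k/r_k\big),\qquad f_*=\max\big(f_B,\max\nolimits_{k\in A}f_k\big),\qquad\eta=\sqrt\varrho .
\]
Then $f_*$ is comparable to $f$. While $f_k\ge\eta f_*$, It\^o's formula gives
\[
d\log f_k=(\gamma_0r_k+o(1))d\sigma+dM_k .
\]
While $f_B\ge\eta f_*$, \eqref{fB} gives $d\log f_B\le C_1\delta^2d\sigma+dM_B$, with $C_1$ independent of $R,\delta$. We freeze each martingale when its condition fails. Their quadratic variations are at most $CS$, so with probability tending to one they all stay below $S^{2/3}$ in modulus.

Consequently there is $L=o(\log(1/\nu))$ with the following property. On any interval where $f_k\ge\eta f_*$, the increment of $\log f_k-\gamma_0r_k\sigma$ has modulus at most $L$. On any interval where $f_B\ge\eta f_*$, the increment of $\log f_B-C_1\delta^2\sigma$ is at most $L$.

\emph{Upper bound.} Let $\bar r=\max(\rr,C_1\delta^2)$. Let $\sigma_1$ maximise $\log f_*-\bar r\sigma$ on $[0,S']$, and let $f_j=f_*$ at time $\sigma_1$. Suppose that $f_j=\eta f_*$ at some earlier time, and let $\sigma_0$ be the last such time. Then
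\[
\log f_*(\sigma_1)-\bar r\sigma_1\le\log f_*(\sigma_0)-\bar r\sigma_0+L+\log\eta .
\]
This contradicts maximality, since $L+\log\eta<0$. So $f_j\ge\eta f_*$ on $[0,\sigma_1]$, and
\begin{equation}\label{up}
\log f_*(\sigma)\le\log f_*(0)+\bar r\sigma+L\qquad(0\le\sigma\le S').
\end{equation}
Since $f_*(0)\le C\|w_0\|/\rho$, the second claim follows for small $\delta$.

\emph{Lower bound.} By Lemma \ref{law}, for small $\delta$ and up to an event of small probability, $\bar r=\rr$ and the supremum defining $\rr$ is attained at some $k\in A$. Start from $w_0=(Z_k(0)/|Z_k(0)|)\cos(kx)$. Then $P_k(0)\ge c/\rho$, so $f_k(0)\ge cf_*(0)$. As long as $f_k\ge\eta f_*$, \eqref{up} gives
\[
\log f_k(\sigma)\ge\log f_k(0)+\rr\sigma-L\ge\log f_*(\sigma)-2L-C>\log(2\eta f_*(\sigma)).
\]
By continuity this persists up to $S'$. At that time $|y_k|\ge c\rho f_k\ge ce^{\rr S'-L}$ and $\|w\|\le Cf_k/\eta$. Now $|y_k|\le C\|w\|_{-2}\le C\|\Pi w\|+C\nu^2\|w\|$ and $\nu^2/\eta=o(\rho)$. Hence $\|\Pi w\|\ge ce^{\rr S'-L}$.
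\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Delta$ be as in Lemma \ref{rough}. Apply Proposition \ref{join} with failure probability $\nu$, and Lemma \ref{sharp} at time $r+t_1$. With probability tending to one,
\[
\Delta/S\ge\rr-\delta'-C/K,
\]
where $C$ does not depend on $K$. By Lemma \ref{rough}, $\Delta/S$ is uniformly integrable. Lemma \ref{law} then gives $\E\Delta\ge(\Gamma-\delta'-C/K-o(1))S$, uniformly in $r$. Summing over the windows $r=0,T,2T,\dots$ yields
\[
\tau\chi\ge\Gamma-\delta'-C/K-o(1).
\]
For the upper bound take $J_{0,t}g$, with $g$ as in Lemma \ref{gauss}. This vector is in $H^1$ for $t>0$. The upper bounds in Lemmas \ref{rough} and \ref{sharp} apply on every window after the first, and give $\tau\chi\le\Gamma+\delta'+1/K+o(1)$. Let $\nu\to0$, and then $\delta'\to0$ and $K\to\infty$. All estimates were uniform in $\theta$ and in the invariant measure.
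\end{proof}

\section{Appendix}
\subsection{Birkhoff coordinates near zero}
Equation \eqref{NLS} is Hamiltonian, with $H(q)=\|q_x\|^2-\frac14\av{|q|^4}$. The following result is due to Kappeler, Lohrmann, Topalov and Zung \cite{KLTZ}. The map is obtained by analytic continuation of the one for the defocusing equation; see \cite{GK} and \cite[Theorem 1.1]{M} for its properties on Sobolev spaces.

\begin{theorem}\label{birk}
There is a real analytic symplectic diffeomorphism $\Psi:q\mapsto(z_k)_{k\in\mathbb Z}$ between neighbourhoods of zero in $L^2(\T;\mathbb C)$ and $\ell^2$, with $\Psi(0)=0$ and with the Fourier transform as differential at zero. For $j=1,\dots,5$ it restricts to an analytic diffeomorphism between neighbourhoods of zero in $H^j$ and $\ell^2_j$. Moreover $\sum_k|z_k|^2=\|q\|^2$, and $\mathcal H=H\circ\Psi^{-1}$ depends only on the actions $\mathcal I_k=|z_k|^2$.
\end{theorem}
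In these coordinates \eqref{NLS} reads $\dot z_k=-i\omega_kz_k$, with $\omega_k=\partial\mathcal H/\partial\mathcal I_k$. The quartic part of $\mathcal H$ is the resonant part of that of $H$:
\[
\mathcal H=\sum_kk^2\mathcal I_k-\tfrac12\Big(\sum_k\mathcal I_k\Big)^2+\tfrac14\sum_k\mathcal I_k^2+O(\|z\|_1^6).
\]
Being analytic and invariant under rotations of each $z_k$, $\mathcal H$ is analytic in the actions on a complex ball $\sum_k(1+k^2)|\mathcal I_k|<c$. Cauchy's estimate gives
\begin{equation}\label{Om}
\Omega_{kj}:=\frac{\partial\omega_k}{\partial\mathcal I_j}=-1+\tfrac12\delta_{kj}+O\big((1+k^2)(1+j^2)\|z\|_1^2\big).
\end{equation}
As $\Psi$ is symplectic, $D\Psi=-i(D\Psi^{-1})^*i$. By duality, $D\Psi(q)$ is therefore within $C\|q\|_2$ of the Fourier transform on $H^j$ for $|j|\le2$.

\subsection{The nilpotent system}
\begin{lemma}[\cite{PW}, see also \cite{BG}]\label{nil}
The system $dX=P\,d\sigma$, $dP=X\,dB$, with a standard real Brownian motion $B$, has top Lyapunov exponent $\gamma_0=6^{1/3}\sqrt\pi/(2\,\Gamma(1/6))$, where $\Gamma(\cdot)$ is Euler's function. There is a smooth positive function $\mathsf N$ on $\mathbb R^2\setminus\{0\}$, homogeneous of degree one, with
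$(P\partial_X+\frac12X^2\partial_P^2)\log\mathsf N=\gamma_0$.
\end{lemma}
Indeed, the angle of $(X,P)$ is an irreducible hypoelliptic diffusion on the circle. The Poisson equation for the centred drift of $\frac12\log(X^2+P^2)$ therefore has a smooth solution, which gives $\mathsf N$.

\end{document}
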